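\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\vn}{VN}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\du}[2]{\langle #1,#2\rangle}
\newcommand{\nor}[1]{\Vert #1\Vert}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1. }\emph{#2}\smallskip\par}

\begin{document}

\title[Ideals, bimodules and Ditkin's condition]{Ideals of $A(G)$, masa-bimodules and Ditkin's condition at infinity}
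\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anoussis, Katavolos and Todorov parametrised the translation invariant weak* closed masa-bimodules in $\cl B(L^2(G))$ by the closed ideals of $A(G)$, and asked whether the ideal can always be recovered. We show that it cannot. The discrete group $\SL_3(\bb Z)$ has a subset which fails spectral synthesis, so its Fourier algebra fails Ditkin's condition at infinity; this settles a problem going back to Eymard. For almost connected groups, the parametrisation is one-to-one precisely when the group has the approximation property. An arbitrary locally compact group $G$ has that property precisely when the parametrisation is one-to-one for $G\times\prod_d U(d)$, and the compact factor cannot be omitted.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact group. A closed ideal $J$ of the Fourier algebra $A(G)$ generates an $L^\infty(G)$-bimodule $\Sat(J)$ in the predual of $\cl B(L^2(G))$, and its annihilator $J^\perp\subseteq\vn(G)$ generates a weak* closed masa-bimodule $\Bim(J^\perp)$. The main theorem of M.~Anoussis, A.~Katavolos and I.~G.~Todorov in \cite{akt} is the formula
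\begin{equation}\label{eq_akt}
\Sat(J)^\perp=\Bim(J^\perp),
\end{equation}
for second countable $G$. They deduce that $J\mapsto\Bim(J^\perp)$ maps the closed ideals onto the weak* closed masa-bimodules invariant under conjugation by the right regular representation. When $A(G)$ has an approximate identity, they show that this map is a bijection, because
\begin{equation}\label{eq_rec}
\Bim(J^\perp)\cap\vn(G)=J^\perp .
\end{equation}
They ask whether (\ref{eq_rec}) holds for all groups \cite[Question 4.8]{akt}.

D.~Andreou \cite[Section 6]{and} extended (\ref{eq_akt}) to all locally compact groups. He also showed that (\ref{eq_rec}) holds for every $J$ exactly when $G$ satisfies \emph{Ditkin's condition at infinity}:
\begin{equation}\tag{$D_\infty$}
u\in\overline{uA(G)}\quad\text{for every }u\in A(G).
\end{equation}
Whether every group satisfies $(D_\infty)$ is a problem which goes back to P.~Eymard \cite{eym}; see \cite{kl}. The condition follows from the approximation property (AP) of U.~Haagerup and J.~Kraus \cite{hk}. To our knowledge, it has not been decided for any group without the AP, and no Fourier algebra was known to lack an (unbounded) approximate identity.

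Our main result, Theorem \ref{th_main}, gives a negative answer. For $G=\SL_3(\bb Z)$ or $\Sp_4(\bb Z)$, we construct $T\in C^*_r(G)$ and $u\in A(G)$ with \emph{disjoint supports} and $\du{T}{u}\neq0$. Thus $(D_\infty)$ and (\ref{eq_rec}) fail, distinct ideals generate the same bimodule, and operator synthesis does not imply spectral synthesis.

It is then natural to ask whether $J\mapsto\Bim(J^\perp)$ is one-to-one exactly when $G$ has the AP. In Section \ref{s_conn} we prove that this is so for almost connected groups. In Section \ref{s_prod} we prove that an arbitrary $G$ has the AP if and only if the map is one-to-one for $G\times\prod_dU(d)$. In Section \ref{s_ex} we show that the equivalence is false in general, by constructing a countable group without the AP whose Fourier algebra has an approximate identity.

The closest earlier results concern approximation properties. V.~Lafforgue and M.~de la Salle \cite{ls} proved that $\SL_3(\bb Z)$ fails the AP. Very recently, T.~de Laat \cite{dl} proved that $C^*_r(\SL_3(\bb Z))$ fails the Banach space approximation property. He constructs an infinite sum of elementary tensors which has trace one and induces the zero operator. To violate $(D_\infty)$, one needs a \emph{single} tensor $T\otimes u$ with non-zero trace and vanishing diagonal.

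Like de Laat, we use I.~Oppenheim's method \cite{opp} of comparing products of averages over root subgroups, taken in two orders. Its version for $\Sp_4(\bb R)$ is due to de Laat and de la Salle \cite{dls}. Lemma \ref{l_stretch} and the sequence of boxes in Section \ref{s_box} are variants of their arguments. The tilings of these boxes and the exact pointwise cancellation in Section \ref{s_main} are the new ingredients. Section \ref{s_prod} rests on a matrix version of P.~Malliavin's method \cite{mal}, which also suggested the periodic functions of Section \ref{s_main}.

\section{Preliminaries}\label{s_prel}

We identify $\vn(G)$ with $A(G)^*$ and set $\du{v\cdot T}{u}=\du{T}{vu}$. Let $T(G)=L^2(G)\hat\otimes L^2(G)$, let $P:T(G)\to A(G)$ be the surjection predual to the inclusion $\vn(G)\subseteq\cl B(L^2(G))$, and let $N(u)(s,t)=u(ts^{-1})$. Then $\Sat(J)$ is the closed span of $N(J)T(G)$, and $P(N(u)h)=uP(h)$ \cite{akt}.

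For a closed set $E\subseteq G$, let $I(E)$ be the ideal of functions vanishing on $E$. Let $J(E)$ be the smallest closed ideal with zero set $E$, that is, the closure of the compactly supported functions vanishing near $E$. The set $E$ satisfies \emph{spectral synthesis} if $I(E)=J(E)$. For second countable $G$, the set $E^*=\{(s,t):ts^{-1}\in E\}$ satisfies operator synthesis if and only if $J(E)$ contains every compactly supported element of $I(E)$ \cite{lt}.

The space $M^{\cb}A(G)$ of completely bounded multipliers is the dual of the completion $Q(G)$ of $L^1(G)$ in the norm of $M^{\cb}A(G)^*$. The group $G$ has the \emph{AP} if $1$ lies in the weak* closure of $A(G)$. Amenable groups have the AP, the AP is stable under extensions, and it implies that $A(G)$ has an approximate identity \cite[Section 1]{hk}.

The next proposition is essentially contained in \cite[Lemma 4.5]{akt} and \cite{and}.

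\begin{proposition}\label{p_ess}
For a closed ideal $J$, let $J_e$ be the closed span of $A(G)J$. Then $\Bim(J^\perp)\cap\vn(G)=J_e^\perp$ and $\Bim(J^\perp)=\Bim(J_e^\perp)$. Hence $(D_\infty)$ is equivalent to the validity of (\ref{eq_rec}) for all $J$, and to the injectivity of $J\mapsto\Bim(J^\perp)$.
\end{proposition}

\begin{proof}
By (\ref{eq_akt}), an operator $T\in\vn(G)$ lies in $\Bim(J^\perp)$ if and only if it annihilates $uP(h)$ for all $u\in J$ and $h\in T(G)$. This is the first formula. The second follows from $J^\perp\subseteq J_e^\perp\subseteq\Bim(J^\perp)$. So each of the last two conditions says that $J=J_e$ for all $J$. This follows from $(D_\infty)$, and it gives $(D_\infty)$ when applied to the closed ideal generated by $u$.
\end{proof}

\begin{lemma}\label{l_her}
Condition $(D_\infty)$ passes to closed subgroups and to quotients by compact normal subgroups.
\end{lemma}

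\begin{proof}
Restriction to a closed subgroup $H$ maps $A(G)$ onto $A(H)$ \cite{herz}. If $K$ is compact and normal, averaging over $K$ is a contractive $A(G/K)$-module projection of $A(G)$ onto $A(G/K)$.
\end{proof}

Suppose that $G$ is discrete. We identify $T\in\vn(G)$ with the function $T\delta_e$, and write $\nor{\cdot}$ for the operator norm and $\nor{\cdot}_A$ for the norm of $A(G)$. Both norms are preserved under extension by zero from a subgroup. Juxtaposition of functions denotes the pointwise product. For finitely supported $f$ and $g$ we have $\nor{f*u*g}_A\le\nor f\nor u_A\nor g$. The uniform probability measure on a finite set $F$ is denoted by $\mu_F$.

\begin{lemma}\label{l_signs}
Let $H$ be a finitely generated nilpotent group with a word metric. There is a constant $C$ such that, if $f_1,\dots,f_M$ are supported in the ball of radius $R\ge2$ and $\varepsilon_j$ are independent random signs, then
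\[
\bb E\Big\Vert\sum_j\varepsilon_jf_j\Big\Vert\le C(\log R)^{1/2}\Big(\sum_j\nor{f_j}^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $V_\rho$ be the ball of radius $\rho$ and let $\eta=1/(2|V_R|)$. By polynomial growth, there is $j\le R^C$ with $|V_{jR}|\ge(1-\eta)|V_{(j+1)R}|$. Put $F=V_{(j+1)R}$ and $\psi(g)=|gF\cap F|/|F|$, so that $1-\eta\le\psi\le1$ on $V_R$.

Let $f$ be supported in $V_R$, and let $f_F$ be the compression of $\lambda(f)$ to $\ell^2(F)$. Then $\lambda(\psi f)=|F|^{-1}\sum_{h\in H}f_{Fh}$. Each $f_{Fh}$ is unitarily equivalent to $f_F$, and each point lies in $Fh$ for exactly $|F|$ elements $h$. Hence $\nor{\psi f}\le\nor{f_F}$. Also $\nor{(1-\psi)f}_1\le\nor f_\infty/2\le\nor f/2$. Thus $\nor{f_F}\le\nor f\le2\nor{f_F}$. It remains to apply the inequality
$\bb E\nor{\sum\varepsilon_jX_j}\le(2\log 2d)^{1/2}(\sum\nor{X_j}^2)^{1/2}$
for $d\times d$ matrices \cite[Theorem 4.1.1]{tropp}, with $d=|F|$.
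\end{proof}

A function $f$ on $\bb Z$ of period $q$ is a linear combination of $q$ characters. Let $|f|_A$ be the sum, and $|f|_{PM}$ the maximum, of the moduli of its coefficients. Then $|f|_A\le q^{1/2}\nor f_\infty$. Both $|\cdot|_{PM}$ and the mean value are multiplicative on functions with coprime periods. If $I\subseteq\bb Z$ is an interval with $|I|\ge q^2$, then
\begin{equation}\label{eq_per}
\nor{f\mu_I}\le2|f|_{PM}.
\end{equation}
Indeed, for each $\theta\in\bb R/\bb Z$, all but at most one of the numbers $|\hat\mu_I(\theta+k/q)|$, $0\le k<q$, are bounded by $q/|I|$.

\section{Boxes and tilings}\label{s_box}

In this section we introduce the groups for which $(D_\infty)$ will fail, and prove the norm estimates needed in Section \ref{s_main}.

Let $\mathfrak s$ be $\mathfrak{sl}_3(\bb R)$ or $\mathfrak{sp}_4(\bb R)$, and let $r=3$ or $r=4$ accordingly. List the roots $\alpha_1,\dots,\alpha_{2r}$ in cyclic order in the plane, and fix a Chevalley basis with root vectors $Z_i$. For a connected Lie group $S$ with Lie algebra $\mathfrak s$ and an integer $D\ge1$, let
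\[
e_i=\exp(DZ_i),\qquad\Gamma=\Gamma(S,D)=\langle e_1,\dots,e_{2r}\rangle .
\]
The group $\Ad\Gamma$ consists of integer matrices in the Chevalley basis, so $\Gamma$ is discrete in $S$. In this section and the next, $C$ denotes constants depending only on $S$ and $D$.

We recall some consequences of Chevalley's commutator formula \cite[Chapter 3]{st}. They hold for every $S$, since $\Ad$ is injective on the analytic subgroup attached to a positive system of roots. A \emph{window} is an interval $W=[i,j]\subseteq[1,2r]$ with $2\le|W|\le r$. The group $U_W=\langle e_i,\dots,e_j\rangle$ is nilpotent, its elements have unique expressions $e_i^{x_i}\cdots e_j^{x_j}$, and the end coordinates $x_i,x_j:U_W\to\bb Z$ are homomorphisms. Put $U^+=U_{[1,r]}$ and $U^-=U_{[r+1,2r]}$. Under $\Ad$ these groups are upper and lower unitriangular. So the elements of $\Omega=U^+U^-$ have unique expressions $e_1^{x_1}\cdots e_{2r}^{x_{2r}}$.

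The list $\alpha_r,\dots,\alpha_1,\alpha_{2r},\dots,\alpha_{r+1}$ is also in cyclic order, and gives a second system of coordinates on $\Omega$. We call the two systems \emph{charts}; indices always refer to positions in the chart in use. The roots of $U^+$ form a positive system, as do those of $U^-$, so each root has a height $\hgt(\alpha_t)\in\{1,2,3\}$. A change of chart alters the coordinate attached to a root $\alpha$ by a polynomial in coordinates of smaller height, whose monomials have total height $\hgt(\alpha)$. In particular, $x_1,x_r,x_{r+1},x_{2r}$ are the same four functions on $\Omega$ in both charts, up to order. We call them the \emph{principal coordinates}.

\begin{lemma}\label{l_mult}
Suppose that $f:\Omega\to\bb C$ depends only on the principal coordinates modulo $q$. Then $\nor{fa}\le Cq^{100}\nor f_\infty\nor a$ for every finitely supported function $a$ on $\Omega$.
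\end{lemma}

\begin{proof}
Reducing $\Ad$ modulo $2Dq$ gives a quotient of $\Gamma$ of order at most $(2Dq)^{100}$. By triangularity, the image of $g^+g^-\in\Omega$ determines the images of $g^+$ and $g^-$. If $\alpha_t$ is a root of $U^\pm$ of height one, with coroot $H_t$, the coefficient of $Z_t$ in $\Ad(g^\pm)H_t$ is $-2Dx_t$. Hence $f$ is the restriction of a function on the quotient with the same supremum. Such a function has Fourier--Stieltjes norm at most $(2Dq)^{100}\nor f_\infty$.
\end{proof}

Given a chart and non-negative integers $k=(k_1,\dots,k_{2r})$, the \emph{box} $B(k)$ is the subset of $\Omega$ on which $0\le x_t<4^{k_t}$ for all $t$. The indices $2,\dots,2r-1$ are called \emph{inner}.

\begin{lemma}\label{l_stretch}
Suppose that $k_t\ge m$ for all $t$, and that $i$ is an inner index with $k_i\le k_t$ for all inner $t$. Let $k'$ be obtained by increasing $k_i$ by one. Then there is a window
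\[
W\in\{[1,r],\ [2,r+1],\ [r,2r-1],\ [r+1,2r]\}
\]
with $i$ in its interior such that $\nor{\mu_{B(k)\cap U_W}-\mu_{B(k')\cap U_W}}\le C2^{-m/3}$.
\end{lemma}

\begin{proof}
We choose $j,l$ with $\alpha_i=\alpha_j+\alpha_l$. If $r=3$ or $\alpha_i$ is long, take $(j,l)=(i-1,i+1)$. If $r=4$ and $\alpha_1$ is long, the remaining cases are $i=2,4,6$, and we take $(j,l)=(1,4),(5,2),(7,4)$ respectively. If $\alpha_1$ is short, reflect these choices by $t\mapsto9-t$.

In every case $i$ lies between $j$ and $l$, one of the four windows contains $j$ and $l$, and at least one of $j,l$ is inner. The $e_t$ with $t$ running from $j$ to $l$, excluding $l$, generate an abelian group $L$ normalised by $e_l$. Write $g^{(h)}=e_l^hge_l^{-h}$. Since $(\operatorname{ad}Z_l)^3Z_j=0$, comparing logarithms gives
\begin{equation}\label{eq_trap}
(e_j^{(h)}e_j^{-1})^2=(e_ie_i^{(h)})^{ch},\qquad h\in\bb Z,
\end{equation}
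where the non-zero integer $c$ is defined by $D[Z_l,Z_j]=cZ_i$.

Put $N_t=4^{k_t}$ and $\delta=2^{-m/3}$; we may assume that $12|c|\delta<1$. By hypothesis, $N_t\ge\delta^{-6}$ and $N_jN_l\ge\delta^{-6}N_i$. Let $\nu$ be uniform on $\{e_l^x:0\le x<N_l\}$. The difference to be estimated is a convolution product of probability measures and of $f*\nu$ or $\nu*f$, where $f=\mu_{B(k)\cap L}-\mu_{B(k')\cap L}$. For a character $\chi$ of $L$, write $\chi(e_t)=\exp(2\pi\mathrm i\theta_t)$ with $|\theta_t|\le1/2$. Summing geometric series, we obtain
\[
|\hat f(\chi)|\le C\min\{1,\ (N_j|\theta_j|)^{-1},\ N_i|\theta_i|,\ (N_i|\theta_i|)^{-1}\}.
\]
So $|\hat f|\le C\delta$ outside the two sets
\[
\Sigma^\pm=\{\chi:\ N_j|\theta_j|\le\delta^{-1},\ \ \delta\le\pm N_i\theta_i\le\delta^{-1}\}.
\]
Let $\Sigma$ be one of these sets and $p\in\vn(L)$ its spectral projection. It suffices to show that $p\lambda(\nu)$ and $p\lambda(\nu)^*$ have norm at most $C\delta$.

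Let $h_0$ be the least integer exceeding $2\delta^{-2}N_i/N_j$. Then $h_0\le3\delta^4\min(N_i,N_l)$. Suppose that $h_0\le h\le\delta^{-2}h_0$, and that both $\chi$ and $\chi'(g)=\chi(g^{(h)})$ belong to $\Sigma$. Then
\[
|2(\theta_j'-\theta_j)|\le\frac4{\delta N_j}<\frac{2h_0\delta}{N_i}\le|ch(\theta_i+\theta_i')|\le6|c|\delta<\frac12 .
\]
This is impossible, since $2(\theta_j'-\theta_j)\equiv ch(\theta_i+\theta_i')$ modulo $1$ by (\ref{eq_trap}). Hence the conjugates of $p$ by $e_l^{nh_0}$, $0\le n\le\delta^{-2}$, are mutually orthogonal.

Let $\xi$ be the image of a unit vector under $\lambda(\nu)$ or $\lambda(\nu)^*$. For one of these $n$ we have $\nor{p\lambda(e_l)^{-nh_0}\xi}\le\delta$. Moreover $\nor{\lambda(e_l)^{-nh_0}\xi-\xi}\le2nh_0/N_l\le6\delta^2$. Thus $\nor{p\xi}\le7\delta$.
\end{proof}

A \emph{tiling} of $B(k)$ consists of a window $W=[i,j]$, an index $s\in\{i,j\}\cap\{r,r+1\}$, and integers $0\le l_t\le k_t$. We require that $l_t=0$ outside $W$, and that $l_t=k_t$ on $W$ except possibly at the endpoint other than $s$. The principal coordinate $x_s$ is the \emph{anchor}. Put $\Delta=B(l)\subseteq U_W$ and
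\begin{align*}
X&=\{g\in B(k):\ 4^{l_i}\mid x_i,\ \ x_t=0\text{ for }t>i\}\subseteq U^+,\\
Y&=\{g\in B(k):\ 4^{l_j}\mid x_j,\ \ x_t=0\text{ for }t<j\}\subseteq U^-.
\end{align*}
Then $B(k)$ is the disjoint union of the tiles $x\Delta y$, $x\in X$, $y\in Y$.

Call two tilings of $B(k)$ \emph{adjacent} if $\sum_t|l_t-l_t'|\le1$. Any two tilings are joined by a chain of at most $C(1+\max k_t)$ adjacent ones. Indeed, we may lower the $l_t$ successively, starting at the end opposite the anchor, until only $l_s$ is non-zero. To change the anchor from $x_r$ to $x_{r+1}$, we use the window $[r,r+1]$, first raising $l_{r+1}$ and then lowering $l_r$.

We now define a sequence of \emph{moves}. Move $n$ leads from a tiled box $B_n=X\Delta Y$ to a tiled box $B_{n+1}=X\Delta'Y'$ with the same number $M_n=|X||Y|$ of tiles. Its anchor is that of the first tiling. There are three kinds of move.

\smallskip
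(a) A \emph{rest} changes neither the box nor the tiling.

(b) A \emph{stretch} passes between the boxes $B(k)$ and $B(k')$ of Lemma \ref{l_stretch}, in either direction. Here $W$ is the window given by that lemma, $\Delta$ and $\Delta'$ are the intersections of the boxes with $U_W$, and $Y'=Y$.

(c) A \emph{reversal} starts at $B(k^m)$, where
\[
k^m_1=k^m_{2r}=m,\qquad k^m_r=k^m_{r+1}=m+1,\qquad k^m_t=m\hgt(\alpha_t)^2\ \text{ otherwise}.
\]
It ends at the box in the other chart with the same exponent attached to each root. Here $W=[1,r]$ and $X=\{e\}$; the sets $\Delta,\Delta'$ are the intersections of the boxes with $U^+$, and $Y,Y'$ are those with $U^-$.

\smallskip
In (c), the change of chart shifts the coordinates of height two and three by at most $C4^{2m}$ and $C4^{5m}$, while the corresponding sides are $4^{4m}$ and $4^{9m}$. Therefore
\begin{equation}\label{eq_rev}
|\Delta\setminus\Delta'|\le C4^{-m}|\Delta|,\qquad|Y\setminus Y'|\le C4^{-m}|Y| .
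\end{equation}

Fix a large integer $m_0$. The moves are grouped in consecutive \emph{rounds} $m=m_0,m_0+1,\dots$. Round $m$ begins with the reversal of $B(k^m)$, after which the two outer exponents equal $m+1$. By repeatedly raising a smallest inner exponent, we reach the box with all inner exponents equal to $10m$. The same procedure leads from $B(k^{m+1})$, in the new chart, to that box, and we run it backwards. Finally we insert rests, so that moves $n$ and $n+1$ always use adjacent tilings of $B_{n+1}$, and so that each of $x_r,x_{r+1}$ (in the new chart) is the anchor of two consecutive moves of the round. Round $m$ has at most $Cm^2$ moves, and the exponents of its boxes lie in $[m,10m]$.

If move $n$ is in round $m$, call a principal coordinate \emph{long} at move $n$ if the corresponding side of $\Delta$ is at least $4^{m-2}$. The sequence has the following properties.
\begin{itemize}
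\item[(M1)] $M_{n+1}/M_n\in\{1/4,1,4\}$.
\item[(M2)] In any two consecutive rounds, each principal coordinate is the anchor of two consecutive moves.
\item[(M3)] The anchors of moves $n-1$, $n$ and $n+1$ are long at move $n$.
\end{itemize}
Property (M1) follows from adjacency, and (M2) from the alternation of charts. For (M3), both tiles of a move in round $m$ have side at least $4^m$ in its anchor, and a side changes by a factor of at most $4$ within a move or between consecutive moves.

From now on $A\lesssim B$ means $A\le m^CB$, where $m$ is the current round. The constant $C$ does not depend on $m_0$.

Consider move $n$, with window $W=[i,j]$, and put $K=\Delta\cup\Delta'$. Since $U_W$ is amenable, it has a non-empty finite subset $F$ with $|KF|\le4|F|$. Define $\phi$ on $U_W$ by
\[
\phi(g)=\frac{|gF\cap KF|}{|F|}\,1_{[0,4^{l_i})}(x_i(g))\,1_{[0,4^{l_j})}(x_j(g)).
\]
Then $\phi$ is finitely supported and equals $1$ on $K$. The first factor has norm at most $2$ in $A(U_W)$, and $x_i,x_j$ are homomorphisms. So the estimate for the Lebesgue constants gives $\nor\phi_A\lesssim1$. By uniqueness of coordinates, multiplication is injective on $X\times\supp\phi\times(Y\cup Y')$.

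Take independent random signs $\varepsilon_x$, $x\in X$, and $\varepsilon'_y$, $y\in Y\cup Y'$. Put $R=|X|^{-1/2}\sum_x\varepsilon_x\delta_x$ and $R_Z=|Y|^{-1/2}\sum_{y\in Z}\varepsilon_y'\delta_y$ for $Z\subseteq Y\cup Y'$, and define
\[
a_n=R*\mu_\Delta*R_Y,\qquad a_n'=R*\mu_{\Delta'}*R_{Y'},\qquad b_n=R*\phi*R_{Y\cup Y'} .
\]
These are real, finitely supported functions on $\Omega$. The supports of $a_n$ and $a_n'$ are $B_n$ and $B_{n+1}$, and for every choice of signs
\begin{equation}\label{eq_ab}
a_nb_n=\mu_{B_n},\qquad a_n'b_n=\mu_{B_{n+1}},\qquad|b_n|=M_n^{-1/2}\ \text{ on }B_n\cup B_{n+1}.
\end{equation}

\begin{proposition}\label{p_est}
Let move $n$ be in round $m$, with anchor $x_s$.

(i) \ \ $\bb E\nor{w(x_s)b_n}_A\lesssim|w|_A$ for every periodic function $w$.

(ii) \ $\bb E\nor{a_n-a_n'}\lesssim2^{-m/3}$.

(iii) Let $f=\prod_tf_t(x_t)$, where $x_t$ runs over the principal coordinates and each $f_t$ has period at most $2^{m-2}$. Then
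\[
\bb E\nor{fa_n}\lesssim\prod_{x_t\text{ long}}|f_t|_{PM}\prod_{x_t\text{ not long}}\nor{f_t}_\infty .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l_signs} for $U^\pm$, we have $\bb E\nor R\lesssim1$ and $\bb E\nor{R_Z}\lesssim(|Z|/|Y|)^{1/2}$. Also $R$ is independent of the $R_Z$.

(i) The coordinate $x_s$ vanishes on $X$ and on $Y\cup Y'$, so $w(x_s)b_n=R*(w(x_s)\phi)*R_{Y\cup Y'}$. Since $x_s$ is a homomorphism on $U_W$, we have $\nor{w(x_s)\phi}_A\le|w|_A\nor\phi_A$.

(ii) Write
\[
a_n-a_n'=R*(\mu_\Delta-\mu_{\Delta'})*R_Y+R*\mu_{\Delta'}*(R_{Y\setminus Y'}-R_{Y'\setminus Y}),
\]
and use Lemma \ref{l_stretch} for a stretch and (\ref{eq_rev}) for a reversal.

(iii) Put $\Delta^\pm=\Delta\cap U^\pm$, and let $f^\pm$ be the product of the factors of $f$ belonging to $U^\pm$. Then
\[
fa_n=\Big(|X|^{-1/2}\sum_{x\in X}\varepsilon_xf^+\mu_{x\Delta^+}\Big)*\Big(|Y|^{-1/2}\sum_{y\in Y}\varepsilon_y'f^-\mu_{\Delta^-y}\Big).
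\]
In coordinates, $x\Delta^+$ and $\Delta^-y$ are products of intervals $I_t$ of length $4^{l_t}$. Hence $f^+\mu_{x\Delta^+}$ and $f^-\mu_{\Delta^-y}$ are convolution products of the functions $f_t\mu_{I_t}$ on the groups $\langle e_t\rangle$, with $f_t=1$ when $x_t$ is not principal. We bound $\nor{f_t\mu_{I_t}}$ by (\ref{eq_per}) if $x_t$ is long, and by $\nor{f_t}_\infty$ otherwise. The claim follows from Lemma \ref{l_signs}, applied to the two independent sums.
\end{proof}

\section{Failure of synthesis in discrete groups}\label{s_main}

In this section we prove our main result.

\begin{theorem}\label{th_main}
Let $G$ be a discrete group containing some $\Gamma(S,D)$; for example, a finite index subgroup of $\SL_n(\bb Z)$, $n\ge3$, or of $\Sp_{2n}(\bb Z)$, $n\ge2$. Then there exist $T\in C_r^*(G)$ and $u\in A(G)$ such that
\[
T(g)u(g)=0\ \text{ for all }g\in G,\qquad\text{and}\qquad\du Tu\neq0 .
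\]
\end{theorem}

We will build $T$ and $u$ from series $\sum t_n$ and $\sum u_n$ for which the products $t_nu_n$ telescope. Periodic cut-offs will ensure that only neighbouring terms interact, and matching moduli will make their cross terms cancel. We first construct the cut-offs.

Put $\epsilon_m=2^{-m/10^4}$. The \emph{profile} of a non-empty periodic subset of $\bb Z$ is its indicator function divided by its density.

\begin{lemma}\label{l_col}
Let $p\le19$ be a prime, and let $q_m$ be the least power of $p$ with $q_m\ge\epsilon_m^{-2}$. If $m_0$ is large, there is a family of pairwise disjoint non-empty subsets of $\bb Z$, called \emph{colours}, with $m^3$ colours of each level $m\ge m_0$, such that:

(i) \ a colour of level $m$ has period $q_m$, and its profile $d$ satisfies $\nor d_\infty\lesssim1$;

(ii) the profiles $d,d'$ of any two colours with levels in $[m-2,m+1]$ satisfy $|d-d'|_{PM}\lesssim\epsilon_m$.
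\end{lemma}

\begin{proof}
Let $V_m$ be the complement of the colours of level at most $m$, so that $V_{m_0-1}=\bb Z$. Independently assign each residue class modulo $q_m$ contained in $V_{m-1}$ to one of $m^3$ new colours, with probability $m^{-5}$ for each, or else to $V_m$. By Hoeffding's inequality, with probability at least $1-4m^3q_me^{-m^2/C}>0$ every new colour $E$ satisfies
\[
|1_E-m^{-5}1_{V_{m-1}}|_{PM}\le m\epsilon_m .
\]
Fix such an outcome. Then $|1_{V_m}-(1-m^{-2})1_{V_{m-1}}|_{PM}\le m^4\epsilon_m$. For large $m_0$, it follows that each $V_m$ has density at least $1/2$, and each colour of level $m$ has density at least $m^{-5}/4$. This proves (i). Dividing by the densities, we see that the profiles of $E$ and of $V_m$ are within $m^C\epsilon_m$ of the profile of $V_{m-1}$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
We may assume that $G=\Gamma(S,D)$. When discussing move $n$, we write $m$ for its round and $\epsilon$ for $\epsilon_m$.

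\step{1}{The periodic functions attached to a move.}
Let $p_1,\dots,p_4$ be $2,3,5,7$ if $n$ is even, and $11,13,17,19$ if $n$ is odd. For each $j$, give move $n$ three colours $E_j^+,E_j^-,E_j^0$ of level $m$ for the prime $p_j$, with profiles $d_j^+,d_j^-,d_j^0$. Since round $m$ has at most $Cm^2$ moves, we can do so without using any colour twice. Put
\[
w_n=\sum_{j=1}^4(1_{E_j^+}-1_{E_j^-}),\qquad d_I^\pm=\prod_{j\in I}d_j^\pm\prod_{j\notin I}d_j^0\quad(I\subseteq\{1,2,3,4\}).
\]
On the support of $d_I^\pm$ we have $w_n=\pm|I|$. For $0\le c\le4$, let $\rho_n^c$ be the average of $(d_I^++d_I^-)/2$ over all $I$ with $|I|=c$. For $c\ge1$, let $\tau_n^c$ be the corresponding average of $(d_I^+-d_I^-)/(2c)$.

The function $\rho_n^c$ is non-negative with mean one, so $|\rho_n^c|_{PM}=1$. On its support, $|w_n|=c$, and $w_k=0$ for every $k\ne n$ of the same parity as $n$. For $c\ge1$, the function $\tau_n^c$ equals $\rho_n^c/w_n$ on this support and vanishes elsewhere. All these functions have supremum $\lesssim1$. For $c,c'\ge1$ we claim that
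\begin{equation}\label{eq_tau}
|w_n|_A\lesssim\epsilon^{-1},\qquad|\tau_n^c|_{PM}\lesssim\epsilon,\qquad|\tau_n^c-\tau_n^{c'}|_{PM}\lesssim\epsilon^2 .
\end{equation}
The first bound holds because each summand of $w_n$ has period at most $19\epsilon^{-2}$. For the others, substitute $d_j^\pm=d_j^0+(d_j^\pm-d_j^0)$ and expand. The four periods are coprime, so every term with at least two differences has $PM$-norm $\lesssim\epsilon^2$. Each $j$ belongs to a proportion $c/4$ of the sets $I$. Hence the remaining terms of $\tau_n^c$ add up to
\[
\frac18\sum_{j=1}^4(d^+_{\{j\}}-d^-_{\{j\}}),
\]
which does not depend on $c$ and has $PM$-norm $\lesssim\epsilon$. This proves (\ref{eq_tau}). Similarly, if moves $k$ and $k'$ have the same parity and lie in rounds between $m-2$ and $m+1$, then
\begin{equation}\label{eq_rho}
|\rho_k^c-\rho_{k'}^{c'}|_{PM}\lesssim\epsilon,\qquad0\le c,c'\le4 .
\end{equation}

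\step{2}{The definition of $t_n$ and $u_n$.}
Let $\beta_n$ be the power of $2$ in $[\epsilon^{3/2},2\epsilon^{3/2})$, and put $\gamma_n=\beta_nM_n^{-1/2}$. By (M1), $\gamma_n/\gamma_{n-1}\in\{1/4,1/2,1,2\}$. So we can choose $c_n,c_n'\in\{1,2,4\}$, $n\ge1$, with
\begin{equation}\label{eq_match}
\gamma_nc_n=\gamma_{n-1}c_{n-1}',\qquad n\ge2 .
\end{equation}

A \emph{register} $j$ is a pair consisting of a principal coordinate, denoted $z_j$, and a parity. There are eight registers. Let $\kappa(n)$ be the register formed by the anchor of move $n$ and the parity of $n$. For $n\ge1$, define the \emph{state} of register $j$ at time $n$ by
\[
\theta_{n,j}=\begin{cases}\rho_n^{c_n}&\text{if }j=\kappa(n),\\
\rho_{n-1}^{c_{n-1}'}&\text{if }n\ge2\text{ and }j=\kappa(n-1),\\
\rho_k^0&\text{otherwise}.\end{cases}
\]
In the last case, $k$ is the last move before $n$ with $\kappa(k)=j$; if there is none, $k\in\{1,2\}$ has the parity of $j$. By (M2), move $k$ lies in round $m-2$ or later. Define on $\Omega$
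\[
\Theta_n=\prod_j\theta_{n,j}(z_j),\qquad v_n=w_n(z_{\kappa(n)}),
\]
and let $F_n=B_n\cap\supp\Theta_n$. By Step 1,
\begin{equation}\label{eq_v}
\text{on }\supp\Theta_k,\qquad|v_n|=\begin{cases}c_n&\text{if }k=n,\\ c_n'&\text{if }k=n+1,\\ 0&\text{otherwise}.\end{cases}
\end{equation}
In particular, the finite sets $F_k$ are pairwise disjoint.

Let $\Lambda_n=\Theta_n/v_n$ and $\Lambda_n'=\Theta_{n+1}/v_n$, with the value $0$ where the numerator vanishes. They are obtained from $\Theta_n$ and $\Theta_{n+1}$ by replacing the state of register $\kappa(n)$ with $\tau_n^{c_n}$ and $\tau_n^{c_n'}$. Put
\[
t_n=\beta_n^{-1}(\Lambda_na_n-\Lambda_n'a_n'),\qquad u_n=\beta_nv_nb_n .
\]

\step{3}{The signs can be chosen so that $\nor{t_n}+\nor{u_n}_A\lesssim\epsilon^{1/2}$.}
By Proposition \ref{p_est}(i) and (\ref{eq_tau}), $\bb E\nor{u_n}_A\lesssim\beta_n\epsilon^{-1}\lesssim\epsilon^{1/2}$. Next,
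\[
\beta_nt_n=(\Lambda_n-\Lambda_n')a_n+\Lambda_n'(a_n-a_n').
\]
The factors of $\Lambda_n$ and $\Lambda_n'$ involve eight primes, and have a common period $q\le C\epsilon^{-16}\le2^{m-2}$. By Lemma \ref{l_mult} and Proposition \ref{p_est}(ii),
\[
\bb E\nor{\Lambda_n'(a_n-a_n')}\lesssim\epsilon^{-1600}2^{-m/3}\le\epsilon^2 .
\]

The products $\Lambda_n$ and $\Lambda_n'$ differ only in the registers $\kappa(n-1)$, $\kappa(n)$ and $\kappa(n+1)$, whose coordinates are long by (M3). Changing one factor at a time, we write $\Lambda_n-\Lambda_n'$ as a sum of at most three products over the registers. One of them contains the factor $\tau_n^{c_n}-\tau_n^{c_n'}$. Each of the others contains both a factor $\tau_n^c$ and a difference of two states to which (\ref{eq_rho}) applies. All remaining factors are states, which have $PM$-norm one and supremum $\lesssim1$. The two registers of a coordinate have coprime periods, so their $PM$-norms multiply. Therefore Proposition \ref{p_est}(iii), (\ref{eq_tau}) and (\ref{eq_rho}) give
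\[
\bb E\nor{(\Lambda_n-\Lambda_n')a_n}\lesssim\epsilon^2 .
\]
Thus $\bb E\nor{t_n}\lesssim\beta_n^{-1}\epsilon^2\le\epsilon^{1/2}$. For each $n$, we fix signs for which $\nor{t_n}+\nor{u_n}_A$ is at most its expectation.

\step{4}{Cancellation.}
For large $m_0$, Step 3 gives
\[
\sum_n(\nor{t_n}+\nor{u_n}_A)\le\sum_{m\ge m_0}m^C\epsilon_m^{1/2}<\frac14 .
\]
Hence $T_0=\sum t_n\in C_r^*(G)$, $u=\sum u_n\in A(G)$, and $|\du{T_0}u|<1/16$.

The function $t_n$ is supported in $F_n\cup F_{n+1}$. By (\ref{eq_v}), $u_n$ vanishes on all other $F_k$. By (\ref{eq_ab}),
\[
t_nu_n=\Theta_n\mu_{B_n}-\Theta_{n+1}\mu_{B_{n+1}} .
\]
Let $n\ge2$ and $g\in F_n$. At $g$ we have $T_0=t_{n-1}+t_n$, $u=u_{n-1}+u_n$ and $t_{n-1}u_{n-1}=-t_nu_n$. By (\ref{eq_ab}), (\ref{eq_match}) and (\ref{eq_v}), the real numbers $u_{n-1}(g)$ and $u_n(g)$ have the same non-zero modulus. If they are opposite, then $u(g)=0$. If they are equal, then $T_0(g)=0$. Since $T_0$ vanishes outside $\bigcup F_n$, it follows that $T_0u$ vanishes outside $F_1$.

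Let $T=T_0-1_{F_1}T_0$, so that $Tu=0$ everywhere. The sides of $B_1$ are longer than the periods of the factors of $\Theta_1$. A non-negative periodic function of mean one has average at least $1/2$ on every interval longer than its period. Applying this to the four principal coordinates, we get
\[
\du{1_{F_1}T_0}u=\sum_g\Theta_1(g)\mu_{B_1}(g)\ge\frac1{16}.
\]
Hence $\du Tu\ne0$.
\end{proof}

\begin{corollary}\label{c_main}
Let $G$ and $T$ be as in Theorem \ref{th_main}, and let $E=\supp T$.

(i) \ \ The group $G$ fails $(D_\infty)$, and $A(G)$ has no approximate identity.

(ii) \ The operator $T$ is not in the weak* closed span of $\{\lambda_g:g\in E\}$, and $E$ fails spectral synthesis. If $G$ is countable, $E^*$ satisfies operator synthesis.

(iii) $\Bim(I(E)^\perp)=\Bim(J(E)^\perp)$, and (\ref{eq_rec}) fails for $J=I(E)$.
\end{corollary}

\begin{proof}
Since $G$ is discrete, $J(E)$ is the closure of the finitely supported elements of $I(E)$, and $I(E)_e=J(E)$. So $T$ annihilates $J(E)$, which contains $uA(G)$, while $u\in I(E)$ and $\du Tu\neq0$. The assertions follow from Proposition \ref{p_ess} and the criterion of \cite{lt} recalled in Section \ref{s_prel}.
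\end{proof}

\section{Almost connected groups}\label{s_conn}

A locally compact group is almost connected if its quotient by the identity component is compact. For these groups we show that the hypothesis of \cite[Lemma 4.5, Corollary 4.7 and Theorem 5.5]{akt} is necessary.

\begin{theorem}\label{th_conn}
For an almost connected group $G$, the following are equivalent:

(i) \ \ $G$ has the AP;

(ii) \ $A(G)$ has an approximate identity;

(iii) $G$ satisfies $(D_\infty)$;

(iv) the map $J\mapsto\Bim(J^\perp)$ is one-to-one.

\noindent If $G$ is second countable, they are also equivalent to:

(v) \ a closed set $E\subseteq G$ satisfies spectral synthesis if and only if $E^*$ satisfies operator synthesis.
\end{theorem}

\begin{proof}
By Section \ref{s_prel}, (i)$\Rightarrow$(ii)$\Rightarrow$(iii)$\Leftrightarrow$(iv), and (ii)$\Rightarrow$(v) is in \cite{lt}. Suppose that $G$ fails the AP. We claim that there are a closed subgroup $H\subseteq G$ and a compact open normal subgroup $K$ of $H$ such that $H/K$ is one of the groups $\Gamma(S,1)$.

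By the Gleason--Yamabe theorem, the quotient of $G$ by some compact normal subgroup is a Lie group with finitely many components. Its identity component fails the AP, since the AP is stable under extensions. So, taking preimages, it suffices to prove the claim when $G$ is a connected Lie group.

Such a group has the AP if all simple factors of a Levi subalgebra have real rank at most one \cite[Theorem C]{hkl}. A simple real Lie algebra of higher rank contains $\mathfrak{sl}_3(\bb R)$ or $\mathfrak{sp}_4(\bb R)$ \cite[Proposition I.1.6.2]{mar}. Let $\mathfrak s$ be such a subalgebra of the Lie algebra of $G$, let $S$ be its analytic subgroup, and let $H$ be the closure in $G$ of $\Gamma=\Gamma(S,1)$.

The continuous homomorphism $g\mapsto\Ad(g)|_{\mathfrak s}$ maps $H$ onto the discrete group $\Gamma(\Ad S,1)$. Its kernel $Z$ is open in $H$, and so is the closure of $Z\cap\Gamma$. The latter group lies in the centre of $S$, which has a cyclic subgroup of finite index. The closure of a cyclic subgroup of a locally compact group is compact or discrete, so $Z$ is compact or discrete. In the first case take $K=Z$. In the second case $H=\Gamma$ is discrete, and we take $K=\{e\}$. This proves the claim.

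By Corollary \ref{c_main} and Lemma \ref{l_her}, (iii) fails. To disprove (v), take $T$ and $u$ for $H/K$ as in Theorem \ref{th_main}, and let $E\subseteq H$ be the preimage of $\supp T$. Let $\pi:A(G)\to A(H/K)$ be restriction followed by averaging over $K$. By \cite{herz}, the lift of $u$ to $H$ extends to an element of $I(E)$. The functional $T\circ\pi$ does not annihilate this element, but it annihilates $J(E)$. So $E$ fails spectral synthesis.

On the other hand, a compact set meets only finitely many of the cosets of $K$ which make up $E$, and cosets of closed subgroups satisfy spectral synthesis \cite{tt}. By a partition of unity, every compactly supported element of $I(E)$ lies in $J(E)$. Hence $E^*$ satisfies operator synthesis.
\end{proof}

\section{Products with a compact group}\label{s_prod}

We now turn to arbitrary locally compact groups. Let $\bb U=\prod_{d\ge1}U(d)$ be the product of the unitary groups.

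\begin{theorem}\label{th_prod}
A locally compact group $G$ has the AP if and only if $G\times\bb U$ satisfies $(D_\infty)$, that is, if and only if $J\mapsto\Bim(J^\perp)$ is one-to-one on the closed ideals of $A(G\times\bb U)$.
\end{theorem}

The proof uses the following lemma, in which the bound is independent of $d$.

\begin{lemma}\label{l_mal}
For every $d$ there are a compact Lie group $L$, a probability measure $\sigma$ on $L$, a normal linear map $\Phi:\vn(L)\to M_d$ and a linear map $\iota:M_d\to\vn(L)$, such that $\nor\Phi_{\cb}\le3$, $\nor\iota_{\cb}\le3$ and
\begin{equation}\label{eq_mal}
\Phi(v\cdot\lambda(\sigma))=0,\qquad\Phi(v\cdot\iota(x))=\sigma(v)x,\qquad v\in A(L),\ x\in M_d .
\end{equation}
\end{lemma}

\begin{proof}
Regard $M_d$ as a real Euclidean space with $(y,z)=\operatorname{Re}\Tr(y^*z)$. Let $f_1,\dots,f_{2d^2}$ be the orthonormal basis of matrix units and their multiples by $\mathrm i$. On $L_0=U(d)\times(\bb R/2\pi\bb Z)^{2d^2}$, with Haar probability measure, define
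\[
h(U,t)=U+\eta\sum_j(\cos t_j)f_j,\qquad\eta=\frac1{2d^3}.
\]
The distribution of $h$ is symmetric, with scalar covariance $s^2=1/(2d)+\eta^2/2$. For a large integer $N$, put
\[
L=L_0^N,\qquad w(g)=N^{-1/2}\sum_{i=1}^Nh(g_i),\qquad\Phi(T)=N^{-1/2}\big[\du T{w_{kl}}\big]_{k,l}.
\]
Since $U$ is a representation of $L_0$ and $\cos t_j$ is positive definite, $\nor\Phi_{\cb}\le1+2d^2\eta\le2$.

In the rest of the proof, constants may depend on $d$ but not on $N$. For $y\in M_d$, let $\psi_y=\exp(\mathrm i(y,h)/\sqrt N)$, regarded as a convolution operator on $L_0$. Then $\psi_y^{\otimes N}=e^{\mathrm i(y,w)}$. For some $c>0$, all Fourier coefficients of $t\mapsto e^{\mathrm ia\cos t}$ have modulus at most $(1+ca^2)^{-1/6}$. This follows from Taylor's formula for small $a$, from van der Corput's lemma for large $a$, and from Parseval's identity and continuity in between. Hence, with a smaller $c$,
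\[
\nor{\psi_y}\le(1+c|y|^2/N)^{-1/6}.
\]
As $(1+c|y|^2/N)^{-N/12}$ decreases with $N$, the functions $(1+|y|^3)\nor{\psi_y}^{N-2}$ have a common integrable majorant for large $N$. Let $\gamma(y)$ be the mean of $\psi_y$, a real even function. By dominated convergence, $Z=\int\gamma(y)^Ndy$ tends to $\int e^{-s^2|y|^2/2}dy>0$.

For $v\in A(L)$, the image under $w$ of the measure $v\,dg$ has Fourier transform $y\mapsto\du{\psi_y^{\otimes N}}v$. It therefore has a continuously differentiable density $p_v$. The functional $\sigma(v)=p_v(0)/p_1(0)$ is positive and unital, so it is a probability measure. Define
\[
\iota(x)=-\frac{\mathrm i\sqrt N}{2Z}\int\Tr(y^*x)\,\psi_y^{\otimes N}dy .
\]
Since $\Tr(y^*x)=(y,x)-\mathrm i(y,\mathrm ix)$, Fourier inversion gives
\[
\du{\iota(x)}v=\frac{\sqrt N}{2p_1(0)}(\partial_x-\mathrm i\partial_{\mathrm ix})p_v(0).
\]
Now (\ref{eq_mal}) follows from the identity $p_{vw_{kl}}(z)=z_{kl}p_v(z)$.

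It remains to bound $\nor\iota_{\cb}$. Let $e\in\vn(L_0)$ be the central projection onto the constants, and write $\psi_y=\gamma(y)e+r_y$. Then $|\gamma(y)|\le\nor{\psi_y}$ and $\nor{r_y}\le\min(\nor{\psi_y},C|y|/\sqrt N)$. The $N$-fold tensor products of $e$ and $1-e$ decompose $\iota$ as the direct sum of the maps
\[
\iota_I(x)=-\frac{\mathrm i\sqrt N}{2Z}\int\Tr(y^*x)\,\gamma(y)^{N-|I|}\,r_y^{\otimes I}\,dy,\qquad I\subseteq\{1,\dots,N\}.
\]
By parity, $\iota_\emptyset=0$. If $|I|\ge2$, the common majorant gives $\nor{\iota_I}_{\cb}\le CN^{-1/2}$.

If $|I|=1$, we use $\sqrt Nr_y\to\mathrm i(y,h)$ and evaluate a Gaussian integral. We find that $\iota_I$ converges, as $N\to\infty$, to the map $x\mapsto\Tr(h^*x)/(2s^2)$ from $M_d$ to $\vn(L_0)$. By Schur orthogonality, $x\mapsto d\Tr(U^*x)$ is a $*$-homomorphism into $\vn(L_0)$. Since $1/(2s^2)\le d$, the limit has completely bounded norm at most $1+2d^3\eta=2$. The domain is finite dimensional, so the convergence holds in that norm. Hence $\nor\iota_{\cb}\le3$ for large $N$.
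\end{proof}

\begin{proof}[Proof of Theorem \ref{th_prod}]
If $G$ has the AP, then so does $G\times\bb U$, which therefore satisfies $(D_\infty)$. Suppose that $G$ fails the AP. Then there is $\varphi\in Q(G)$ which annihilates $A(G)$ and has $\varphi(1)=1$.

Consider the functionals $f\mapsto\omega(f\cdot T)$ on $M^{\cb}A(G)$, where $T$ is a contraction in $M_d(\lambda(L^1(G)))$ for some $d$, and $\omega$ is a normal contractive functional on $M_d(\vn(G))$. They lie in the unit ball of $Q(G)$, and form an absolutely convex set, as one sees by taking direct sums. By Kaplansky's density theorem they norm $M^{\cb}A(G)$, so they are dense in that ball. Successive approximation now gives
\[
\varphi(f)=\sum_n\omega_n(f\cdot T_n),\qquad T_n\in\vn(G)\otimes M_{d_n},\quad\nor{T_n},\nor{\omega_n}\le C2^{-n}.
\]

Let $L_n,\sigma_n,\Phi_n,\iota_n$ be given by Lemma \ref{l_mal} for $d_n$, and put $L=\prod L_n$ and $\sigma=\bigotimes\sigma_n$. Let $\tilde\iota_n(x)=\iota_n(x)\otimes\lambda(\bigotimes_{k\ne n}\sigma_k)$. Let $\tilde\Phi_n$ be the canonical $*$-homomorphism $\vn(L)\to\vn(L_n)$ followed by $\Phi_n$. By (\ref{eq_mal}),
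\[
\tilde\Phi_k(v\cdot\tilde\iota_n(x))=\delta_{kn}\,\sigma(v)x
\]
when $v$ is a finite product of functions of single coordinates, and hence for all $v\in A(L)$. The series
\[
T=\sum_n(\mathrm{id}\otimes\tilde\iota_n)(T_n),\qquad u=\sum_n\omega_n\circ(\mathrm{id}\otimes\tilde\Phi_n)
\]
converge absolutely in $\vn(G\times L)$ and $A(G\times L)$. They satisfy
\[
\du T{(f\otimes v)u}=\varphi(f)\sigma(v),\qquad f\in A(G)\cup\{1\},\ v\in A(L).
\]
Thus $T$ annihilates $uA(G\times L)$, while $\du Tu=1$. Since $L$ is isomorphic to a closed subgroup of $\bb U$, Lemma \ref{l_her} shows that $G\times\bb U$ fails $(D_\infty)$.
\end{proof}

\section{Approximate identities without the AP}\label{s_ex}

In this section we show that Theorem \ref{th_conn} does not extend to all groups, and that the factor $\bb U$ is needed in Theorem \ref{th_prod}.

\begin{theorem}\label{th_ex}
There is a countable discrete group $G$ without the AP such that $A(G)$ has an approximate identity. In particular, $J\mapsto\Bim(J^\perp)$ is one-to-one for $G$ and for $\bb U$, but not for $G\times\bb U$.
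\end{theorem}

We use random sets as in \cite{davie}, and a Cauchy sequence of measures as in \cite{ls}. The last part of the proof is the median argument of I.~Chatterji and K.~Ruane \cite{cr}, which does not need local finiteness.

\begin{proof}
For $n\ge5$, choose disjoint sets $D_n,D_n'\subseteq\bb Z/2^n\bb Z$ with $2^{n-5}$ and $2^{n-3}$ elements such that
\begin{equation}\label{eq_davie}
\nor{\mu_{D_n}-\mu_{D_n'}}\le Cn^{1/2}2^{-n/2}.
\end{equation}
To do so, assign the points independently with probabilities $1/32$ and $1/8$, apply Hoeffding's inequality to each Fourier coefficient, and reassign $O(n^{1/2}2^{n/2})$ points to correct the cardinalities. Let $E_n$ and $E_n'$ be the sets of pairs $(x,y)$ with $x-y\in D_n$ and $x-y\in D_n'$. Then $|E_n'|=|E_{n+1}|=2^{2n-3}$.

Call two distinct pairs \emph{neighbours} if they have the same first entry or the same second entry. This defines graphs on $E_n'$ and $E_{n+1}$ of degrees less than $2^{n-2}$ and $2^{n-3}$. By the Sauer--Spencer theorem \cite{ss}, two graphs on $M$ vertices can be placed edge-disjointly if twice the product of their maximal degrees is less than $M$. So there is a bijection $(x,y)\mapsto(x',y')$ from $E_n'$ to $E_{n+1}$ which never takes neighbours to neighbours. Let $G$ have generators $a_{n,x}$ and $b_{n,x}$, where $n\ge5$ and $x\in\bb Z/2^n\bb Z$, and relations
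\[
a_{n,x}b_{n,y}=a_{n+1,x'}b_{n+1,y'},\qquad(x,y)\in E_n' .
\]

The presentation complex is a square complex with one vertex. In the link of this vertex, a relation $ab=a'b'$ gives four edges. They join the end of $a$ to the start of $b$, the end of $a'$ to the start of $b'$, the starts of $a$ and $a'$, and the ends of $b$ and $b'$. Edges of the last two kinds join levels $n$ and $n+1$, so the link is bipartite. It has no multiple edges, because $E_n\cap E_n'=\emptyset$ and by the choice of the bijections. By Gromov's link condition \cite[Chapter II.5]{bh}, the universal cover is a CAT(0) square complex. Its $1$-skeleton is the Cayley graph of $G$, with word length $|g|$.

We use three facts about such complexes. The $1$-skeleton is a median graph, in which every $4$-cycle bounds a square \cite{che}. Its intervals embed isometrically in $\bb Z^2$ \cite{bcgnw}. The functions $e^{-t|g|}$, $t>0$, are positive definite \cite{nr}.

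Let $\varphi_n$ be the average of the point masses at $a_{n,x}b_{n,y}$ over $(x,y)\in E_n$. By the relations, the same average over $E_n'$ is $\varphi_{n+1}$. If $\nor v_{M^{\cb}A(G)}\le1$, then $v(a_{n,x}b_{n,y})=(\xi_x,\zeta_y)$ for vectors in the unit ball of a Hilbert space \cite{bf}. By (\ref{eq_davie}),
\[
|\varphi_n(v)-\varphi_{n+1}(v)|=2^{-n}\Big|\sum_{x,y}(\mu_{D_n}-\mu_{D_n'})(x-y)\,(\xi_x,\zeta_y)\Big|\le Cn^{1/2}2^{-n/2}.
\]
So $(\varphi_n)$ converges in $Q(G)$ to some $\varphi$ with $\varphi(1)=1$. Since $4$-cycles bound squares, $\varphi_n$ and $\varphi_k$ have disjoint supports when $|n-k|\ge2$. Hence $\varphi$ annihilates the finitely supported functions, and so all of $A(G)$. Thus $G$ fails the AP.

Next, let $f,\xi,\zeta$ be non-negative and finitely supported, with $f(g)=0$ for $|g|>k$. Given $g\in\supp f$ and $h\in G$, let $p$ be the median of $e$, $g$ and $gh$. Then $g=pq$, $h=q^{-1}s$ and $gh=ps$, where lengths add in each product and $|p|,|q|\le k$. By the embedding of intervals, an element has at most $(2k+1)^2$ factorisations in which lengths add and the first factor has length at most $k$.

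Restrict the matrices $[f(pq)]$, $[\xi(q^{-1}s)]$ and $[\zeta(ps)]$ to such factorisations. Their Hilbert--Schmidt norms are at most $2k+1$ times the $\ell^2$-norms of $f$, $\xi$ and $\zeta$. Consequently,
\[
\sum_{g,h}f(g)\xi(h)\zeta(gh)\le(2k+1)^3\nor f_2\nor\xi_2\nor\zeta_2 .
\]
So $\nor f\le(2k+1)^3\nor f_2$, and the same follows for complex $f$. By duality, the restriction of $u\in A(G)$ to $\{g:|g|\le k\}$ has $\ell^2$-norm at most $(2k+1)^3\nor u_A$. It follows that $e^{-t|\cdot|}u\in\ell^2(G)$ for all $t>0$.

Since $\nor\cdot_A\le\nor\cdot_2$, we have $1_Fe^{-t|\cdot|}u\to e^{-t|\cdot|}u$ in $A(G)$ as the finite set $F$ increases to $G$. The multipliers $e^{-t|\cdot|}$ are contractive and tend to $1$ pointwise, so $e^{-t|\cdot|}u\to u$ as $t\to0$. Given finitely many $u_i\in A(G)$ and $\delta>0$, we can therefore choose $t$, and then $F$, so that $v=1_Fe^{-t|\cdot|}$ satisfies $\nor{vu_i-u_i}_A<\delta$ for all $i$. Hence $A(G)$ has an approximate identity. The last assertion follows from Proposition \ref{p_ess} and Theorem \ref{th_prod}.
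\end{proof}

Our results do not decide $(D_\infty)$ for every discrete group. A cocompact lattice in $\SL_3(\bb R)$ fails the AP \cite{ls}, so its product with $\bb U$ fails $(D_\infty)$, but Theorem \ref{th_main} does not apply to the lattice itself.

\begin{question}
Does a cocompact lattice in $\SL_3(\bb R)$ satisfy $(D_\infty)$?
\end{question}

\end{document}
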